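\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\eps}{\epsilon}
\newcommand{\hn}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\ent}{Ent}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\He}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Log-Sobolev inequality for the continuum sine-Gordon model\\ at large coupling, uniformly in the volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
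We prove that the massive continuum sine-Gordon model satisfies a Log-Sobolev inequality uniformly in both the lattice spacing and the volume. This holds for all $\beta<8\pi$, all masses, and couplings of any size, provided that the cosine and the mass term have a common minimum. Uniformity in the volume was previously known only at weak coupling. A mass gap follows. For the other sign of the coupling, we show that the uniform inequality is equivalent to a Gaussian bound on linear observables. Both results come from a criterion for two-dimensional ferromagnetic measures which does not require mixing in arbitrary external fields.
\end{abstract}

\section{Introduction and results}

\subsection{Introduction}

A Log-Sobolev inequality with a constant independent of the volume is a strong way of saying that a field is in a single massive phase. It gives concentration of measure and exponential relaxation of the Glauber dynamics; see \cite{BGL,BBD}. For the singular measures of Euclidean field theory, the main tool for proving such inequalities is the multiscale Bakry--\'Emery criterion of Bauerschmidt and Bodineau \cite{BB}. They applied it to the massive sine-Gordon model with $\beta<6\pi$, and Radu \cite{Radu} recently reached the whole subcritical range $\beta<8\pi$. In both works the constant is uniform in the lattice spacing, but it is uniform in the volume only if the dimensionless coupling is small.

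There is a structural reason for this restriction. The multiscale criterion asks for a bound at every field configuration, or equivalently in every external field. Shifting the field by half a period reverses the sign of the coupling and produces a constant external field, so the criterion cannot distinguish the two signs. For one sign the potential has two symmetric global minima at large coupling, and a phase transition is expected. We give a different criterion, stated in Section~\ref{sec:intro-crit}, and use it to prove the following. Precise statements are in Section~\ref{sec:intro-sg}.

\begin{theorem}
Let $\beta<8\pi$, and let the coupling have the sign for which the potential is minimal at $\varphi=0$. Then, for every mass and every size of the coupling, the massive continuum sine-Gordon model satisfies a Log-Sobolev inequality for Glauber dynamics, uniformly in the lattice spacing and in the volume.
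\end{theorem}

\subsection{Monotone drifts and Log-Sobolev inequality}
\label{sec:intro-crit}

Let $0<\eps\le1\le L$ with $L/\eps$ an integer, and let $\Lambda=\eps\Z^2/L\Z^2$, with torus distance $|x-y|$. We write $\int f=\eps^2\sum_x f(x)$, $(f,g)=\int fg$ and $|f|_2^2=(f,f)$. Gradients, white noise and Brownian motion on $\R^\Lambda$ refer to this inner product. A measure $\mu$ on $\R^\Lambda$ satisfies $\mathrm{LSI}(\gamma)$ if, for all smooth $F>0$,
\[
\ent_\mu F=\E_\mu F\log F-\E_\mu F\log\E_\mu F\le\frac2\gamma\,\E_\mu|\nabla\sqrt F|_2^2 .
\]
A random field $\xi$ is \emph{$\chi$-subgaussian} if $\E e^{(f,\xi)}\le e^{\chi|f|_2^2/2}$ for all $f\in\R^\Lambda$. We fix a partition of $\Lambda$ into rectangles $Q_i$ with sides between $1$ and $4$, and points $x_i\in Q_i$.

Let $\pi\propto e^{-U}$ be a probability measure on $\R^\Lambda$, with $U$ even and translation invariant. As a purely qualitative assumption, $U$ is the sum of a positive definite quadratic form and a smooth function that is bounded together with all its derivatives. Define $b:\R^\Lambda\to\R^\Lambda$ by
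\[
\nabla U(Y)=Y-b(Y).
\]
The quantitative assumptions involve two constants $K\ge1$ and $\kappa_0>0$.
\begin{itemize}
\item[(A1)] If $Y\le Y'$ pointwise, then $b(Y)\le b(Y')$ pointwise.
\item[(A2)] There are seminorms $N_i$ with $N_i(f)\le|1_{Q_i}f|_2$, and with $\E N_i(\xi)^2\le K$ for every $1$-subgaussian $\xi$, such that for all $Y,D,x$,
\[
|b(Y+D)(x)-b(Y)(x)|\le K\sum_ie^{-\kappa_0|x-x_i|}N_i(D).
\]
\item[(A3)] $b(Y+a)-b(Y)\le K+(1-1/K)a$ for all $Y$ and all constant fields $a\ge0$.
\item[(A4)] $\pi$ is $K$-subgaussian.
\end{itemize}

\begin{theorem}\label{thm:crit}
Under \textup{(A1)--(A4)}, the measure $\pi$ satisfies $\mathrm{LSI}(\gamma)$ with $\gamma>0$ depending only on $K$ and $\kappa_0$.
\end{theorem}

No smallness is assumed. Conditions (A1)--(A3) say that $\pi$ is ferromagnetic, quasi-local and confining, and they allow phase transitions. The only condition on the phase is (A4), and such a condition is necessary by the Herbst argument. The seminorms in (A2) are there because $Y$ will be as rough as white noise. For $\eps=1$ one can take $N_i(f)=|1_{Q_i}f|_2$.

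\subsection{Continuum sine-Gordon model}
\label{sec:intro-sg}

We use the normalisation and the sign convention of \cite{BB}. For $0<\beta<8\pi$, $m>0$ and $z\in\R$, let
\begin{equation}\label{e:model}
\nu_{\eps,L}(d\varphi)\propto e^{-\frac12(\varphi,A\varphi)-V_0(\varphi)}d\varphi,\qquad
A=-\Delta^\eps+m^2,\qquad V_0(\varphi)=2z_\eps\int\cos(\sqrt\beta\varphi),
\end{equation}
where $z_\eps=z\eps^{-\beta/4\pi}$ and $\Delta^\eps$ is the lattice Laplacian. Then $\E|\nabla F|_2^2=\eps^{-2}\sum_x\E(\partial F/\partial\varphi_x)^2$ is the Glauber Dirichlet form of \cite{BB}. The potential is minimal at $\varphi=0$ when $z\le0$.

\begin{theorem}\label{thm:main}
Let $0<\beta<8\pi$, $m>0$ and $z\le0$. There is $\gamma(\beta,z,m)>0$ such that $\nu_{\eps,L}$ satisfies $\mathrm{LSI}(\gamma(\beta,z,m))$ for all $\eps\le1\le L$.
\end{theorem}

The next theorem covers both signs. It shows that the Log-Sobolev inequality can only degenerate if it already degenerates on exponentials of linear functions.

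\begin{theorem}\label{thm:equiv}
Let $0<\beta<8\pi$, $m>0$, $z\in\R$ and $\chi<\infty$. There is $\gamma(\beta,z,m,\chi)>0$ such that, for all $\eps\le1\le L$, if $\nu_{\eps,L}$ is $\chi$-subgaussian then it satisfies $\mathrm{LSI}(\gamma(\beta,z,m,\chi))$. Conversely, $\mathrm{LSI}(\gamma)$ implies that $\nu_{\eps,L}$ is $1/\gamma$-subgaussian.
\end{theorem}

\begin{corollary}\label{cor:gap}
In the setting of Theorem~\ref{thm:main}, there are $C,c>0$ depending only on $\beta,z,m$ such that, for all $f,g\in\R^\Lambda$,
\[
|\E_{\nu_{\eps,L}}(f,\varphi)(g,\varphi)|\le Ce^{-c\dist(\supp f,\supp g)}|f|_2|g|_2 .
\]
\end{corollary}

For comparison, the bounds of \cite[Theorem~1.6]{BB} and \cite[Theorem~1.1]{Radu} are uniform in $L$ when $|z|m^{-2+\beta/4\pi}$ is small. They then hold for both signs of $z$ and are asymptotically sharp. For other couplings they depend on $L$; the bound in \cite{Radu} is exponentially small in $L^2$. For constructions of the measure in the full subcritical range see \cite{DH,Pelaic}. Exponential decay of correlations at weak coupling is proved in \cite{Barashkov,GM}. For $z\le0$, correlation inequalities give infinite volume limits at any coupling \cite{FP,BW}, but to our knowledge Corollary~\ref{cor:gap} is new.

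Volume-uniform inequalities beyond weak coupling are known for the $\varphi^4$ and sinh-Gordon models \cite{BD,ABBD}. They rely on the Ding--Song--Sun inequality, by which zero is the worst external field. The shift by half a period shows why this should not be expected for the cosine.

\subsection{Discussion of the approach and of further directions}

We apply Theorem~\ref{thm:crit} to the law of $Y=t^{-1/2}\varphi+\xi$, where $\xi$ is white noise and $t$ is small but independent of the volume and of order one as $\eps\to0$. This is the Pauli--Villars decomposition, which was used in \cite{BD} because it preserves the ferromagnetic structure. Condition (A4) comes from a bound of Fr\"ohlich and Park \cite{FP}.

Condition (A2) is an ultraviolet estimate, proved in Section~\ref{sec:sg}. Its proof follows the strategy of Radu \cite{Radu}: split the potential into a shift-invariant and an oscillating part, use two differences on the first, and for the second average over an independent phase and differentiate the Gaussian density. We need a different covariance decomposition and rough directions, so we give a complete proof.

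The proof of Theorem~\ref{thm:crit} has three steps. First, (A4) bounds the influence of a boundary at distance $r$ by $O(1/r)$. Newman's covariance inequality \cite{Newman} improves this to $o(1/r)$, which in two dimensions is a finite-size condition for rapid decay. Second, we pass to the dynamics by adapting the recursion of Martinelli and Olivieri \cite{MO}. The classical third step would go through strong spatial mixing \cite{MOS,SZ}, that is, through uniformity in the boundary conditions. This is not available here, since very large boundary values shift the phase of the cosine deep inside the domain. Instead we prove a log-Harnack inequality with a small constant and an error term for large fields. We combine it with the transport of Otto and Villani \cite{OV} and a Lyapunov function in the spirit of \cite{CGWW}. The use of Harnack inequalities for this purpose goes back to \cite{Wang,BGL01}.

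Several questions remain. Our constant $\gamma$ is far from sharp. We do not treat Kawasaki dynamics, for which the constraint destroys (A1). For large $z>0$ the uniform inequality is expected to fail, in line with Coleman's prediction for $\beta=4\pi$ \cite{Coleman}. We do not prove this.

\section{Log-Sobolev inequality and monotone dynamics}
\label{sec:crit}

In this section we prove Theorem~\ref{thm:crit}. The constants $C,c$ and those implicit in $\lesssim$ depend only on $K$ and $\kappa_0$. We write $B_r=\{|y|\le r\}$, and $|B|=\int1_B$.

\subsection{Norms and comparison of solutions}

For a small $\kappa>0$, put
\[
|f|_{\infty,x}=\max_ye^{-\kappa|x-y|}|f(y)|,\qquad |f|_{2,x}=|e^{-\kappa|x-\cdot|}f|_2 .
\]
A \emph{weight} is a function $\omega>0$ on $\Lambda$ such that $\log\omega$ is $\kappa$-Lipschitz.

\begin{lemma}\label{lem:norm}
There are $\kappa,c_0,C_*>0$ and seminorms $\|\cdot\|_x$ such that
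\begin{equation}\label{e:norms}
\|f\|_x\le|f|_{\infty,x},\qquad \|f\|_x\lesssim|f|_{2,x},\qquad \|f\|_x\le e^{\kappa|x-y|}\|f\|_y ,
\end{equation}
and such that $\delta b=b(Y+D)-b(Y)$ satisfies, for every weight $\omega$,
\begin{equation}\label{e:lip}
|\delta b|_{\infty,x}\le\min\{C_*\|D\|_x,\ K+(1-c_0)\|D\|_x\},\qquad |\omega\,\delta b|_2\lesssim|\omega D|_2 .
\end{equation}
Moreover, for $K$-subgaussian $\xi$ and $B\subset\Lambda$,
\begin{equation}\label{e:mom}
\E\|1_B\xi\|_x^2\lesssim e^{-\kappa\dist(x,B)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa\le\kappa_0/4$ and $S_x(f)=\max_ie^{-\kappa|x-x_i|}N_i(f)$. By (A2), $|\delta b|_{\infty,x}\le K_1S_x(D)$ for some $K_1$, and the weighted $L^2$ bound holds. Define
\[
\|f\|_x=\inf_X\{|X|_{\infty,x}+2K_1S_x(f-X)\}.
\]
Since $S_x(X)\lesssim|X|_{\infty,x}$, this seminorm is equivalent to $S_x$. This gives \eqref{e:norms}, the first bound in \eqref{e:lip}, and \eqref{e:mom} on bounding the maximum over $i$ by a sum.

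If $a=|X|_{\infty,y}$, then $|X|\le a+a(e^{\kappa|\cdot-y|}-1)$. Use (A1), then (A3) for the first term and (A2) for the second:
\[
|b(Y+X)(y)-b(Y)(y)|\le K+(1-1/K+C\kappa)a ,
\]
with $C$ independent of $\kappa$. Fix $\kappa$ so that $C\kappa\le c_0:=1/2K$. Then $|\delta b|_{\infty,x}\le K+(1-c_0)|X|_{\infty,x}+K_1S_x(D-X)$ for every $X$. Since $c_0\le1/2$, this is the remaining bound.
\end{proof}

For $B\subset\Lambda$ and $h\in\R^\Lambda$, consider
\begin{equation}\label{e:sde}
dY_t=1_B\big[(b(Y_t)-Y_t+h)\,dt+\sqrt2\,dW_t\big].
\end{equation}
The solution converges in law to $\pi_h(\,\cdot\,|Y_{B^c})$, where $\pi_h\propto e^{(h,Y)}\pi$. We write $\E_h$ for the expectation under $\pi_h$. Unless stated otherwise $B=\Lambda$ and $h=0$, and $P_t$ is the corresponding semigroup. Solutions that are compared always have the same noise.

By (A1), increasing the initial condition or the drift increases the solution. Hence $\pi_h(\,\cdot\,|Y_{B^c})$ increases stochastically with $h$ and $Y_{B^c}$. Also by (A1), $\pi$ satisfies the FKG inequality.

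\begin{lemma}\label{lem:comp}
Let $D_t$ be the difference of two solutions of \eqref{e:sde} with fields $h$ and $0$, where $D_0$ vanishes outside $B$. Then $D_t=e^{-t}D_0+X_t$, and for any $a\ge\|D_0\|_x$,
\begin{equation}\label{e:diss}
\|D_t\|_x\le e^{-t}a+|X_t|_{\infty,x}\le e^{-c_0t}a+(1-e^{-c_0t})\frac{K+|h|_{\infty,x}}{c_0}.
\end{equation}
If $h=0$, then for every weight $\omega$,
\begin{equation}\label{e:speed}
\|D_t\|_x\le e^{Ct}\|D_0\|_x,\qquad|\omega D_t|_2\le e^{Ct}|\omega D_0|_2 .
\end{equation}
If $h\ge0$, then $\pi_h(\,\cdot\,|Y_{B^c})$ and $\pi(\,\cdot\,|Y_{B^c})$ have a coupling whose difference $D$ satisfies
\begin{equation}\label{e:coup}
h(x)\le D(x)\lesssim1+|h|_{\infty,x}\qquad(x\in B).
\end{equation}
\end{lemma}

\begin{proof}
We have $X_t=\int_0^te^{-(t-s)}1_B(\delta b_s+h)\,ds$, so \eqref{e:diss} and \eqref{e:speed} follow from \eqref{e:lip} and Gronwall's lemma. For \eqref{e:coup}, take $D_0=0$, note that $\delta b_s\ge0$, and let $t\to\infty$.
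\end{proof}

By \eqref{e:lip}, $\He U$ is bounded in operator norm. We use the following standard consequences of the lower bound $\He U\ge-C$; see \cite{Wang} and \cite[Sections~4.7 and 5.6]{BGL}. For $F>0$ and any bounded or Lipschitz $G$,
\begin{gather}
P_1\log F(Y+D)\le\log P_1F(Y)+C|D|_2^2,\qquad (P_1F(Y+D))^2\le e^{C|D|_2^2}P_1F^2(Y),\label{e:harnack}\\
|\nabla P_1G|_2^2\lesssim P_1G^2.\label{e:revP}
\end{gather}

\subsection{Influence of a distant field}

The role of a plus boundary condition at distance $R$ is played by the field $h_R(x)=e^{\kappa(|x|-R)}$. Note that $|h_R|_{\infty,x}=h_R(x)$. Let
\[
\delta(R)=\E_{h_R}Y(0).
\]
This function is nonnegative and nonincreasing, and it is bounded for $R\ge0$ by \eqref{e:coup}.

\begin{proposition}\label{prop:static}
For every $p$, we have $\delta(R)\le C_pR^{-p}$ for all $R\ge1$.
\end{proposition}

By monotonicity and translation invariance,
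\begin{equation}\label{e:nest}
\delta(R+|y|)\le\E_{h_R}Y(y)\le\delta(R-|y|).
\end{equation}
The function $\lambda(a)=L^{-2}\log\E_\pi e^{a\int Y}$ is convex, and $0\le\lambda(a)\le Ka^2/2$. Hence $a\lambda'(a)\le\lambda(2a)\le2Ka^2$. For a constant field $a>0$ this gives the first bound below, and the second follows from $h_R\le e^{\kappa(L-R)}$:
\begin{equation}\label{e:const}
\E_aY(0)\le2Ka,\qquad\delta(R)\lesssim e^{-\kappa R/2}\quad(R\ge2L).
\end{equation}

\begin{lemma}\label{lem:entropy}
For $1\le r\le R$, let $e^\psi$ be the density of the marginal of $\pi_{h_R}$ on $B_r$ with respect to that of $\pi$. Let $H(r,R)=\E_{h_R}\psi$ be the relative entropy of these marginals. Then
\[
0\le\nabla\psi\lesssim h_r\ \text{ on }B_r,\qquad H(r,R)\lesssim r\delta(R-r),\qquad r\delta(r)\lesssim1 .
\]
\end{lemma}

\begin{proof}
On $B_r$ we have $\nabla\psi=h_R+\E_{h_R}[b(Y)|Y_{B_r}]-\E_\pi[b(Y)|Y_{B_r}]$. By \eqref{e:coup} with $B=B_r^c$, the two conditional measures have a coupling with $0\le D\lesssim h_r$. The bound on $\nabla\psi$ follows from (A1) and \eqref{e:lip}. Since $\E_\pi\psi\le0$, a monotone coupling of $\pi$ and $\pi_{h_R}$, together with \eqref{e:nest}, gives
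\[
H(r,R)\le\E_{h_R}\psi-\E_\pi\psi\lesssim\int_{B_r}h_r(y)\,\E_{h_R}Y(y)\,dy\lesssim r\delta(R-r).
\]
On the other hand, (A4) and the entropy inequality give $(\E_{h_R}\int_{B_r}Y)^2\le2K|B_r|H(r,R)$. Take $R=2r$ and $1\le r\le2L$, so that $|B_r|\gtrsim r^2$. By \eqref{e:nest} we obtain $(r\delta(3r))^2\lesssim r\delta(r)$. By induction $r\delta(r)$ is bounded for $r\le6L$, and \eqref{e:const} covers larger $r$.
\end{proof}

The next lemma improves this borderline bound at one scale.

\begin{lemma}\label{lem:onescale}
For all $\eta>0$ and $r_0\ge1$ there is $r_1=r_1(\eta,r_0,K,\kappa_0)$ such that $r\delta(r)\le\eta$ for some $r\in[r_0,r_1]$.
\end{lemma}

\begin{proof}
Let $S(x)=\E_\pi Y(0)Y(x)$. Then $S\ge0$ by FKG and $\int S\le K$ by (A4). Put $\sigma(r)=\int_{r/2\le|x|\le3r}S$. We claim that for all $r,a\ge1$,
\begin{equation}\label{e:newman}
r\delta(4r)\lesssim a^{-1/2}+e^a\big(\sigma(r)+re^{-\kappa r/2}\big).
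\end{equation}
Among the radii $r=7^kr_0$, $0\le k<n$, one has $\sigma(r)\le K/n$. So the lemma follows by choosing first $a$ and then $r_0$ and $n$ large.

By \eqref{e:const} we may assume $r\le2L$. Let $\psi$ be the log-density of $\pi_{h_{3r}}$ on $B_{2r}$, and let $G=r^{-1}\int_{B_r}Y$. By \eqref{e:nest},
\[
r\delta(4r)\lesssim\E_\pi[e^\psi G]\le\cov_\pi(e^{\psi\wedge a},G)+\E_{h_{3r}}[1_{\psi>a}|G|].
\]
Lemma~\ref{lem:entropy} gives $H(2r,3r)\lesssim1$. Hence $\pi_{h_{3r}}(\psi>a)\lesssim1/a$, and $\E_{h_{3r}}G^2\lesssim1$ by (A4) and the entropy inequality. The last term is therefore $O(a^{-1/2})$.

For the covariance we argue as in \cite{Newman}. The function $Ce^a\int_{B_{2r}}h_{2r}Y-e^{\psi\wedge a}$ is increasing, so FKG gives
\[
\cov_\pi(e^{\psi\wedge a},G)\lesssim\frac{e^a}r\int_{B_{2r}}h_{2r}(y)\int_{B_r}S(x-y)\,dx\,dy .
\]
For $|y|\ge3r/2$ the inner integral is at most $\sigma(r)$, and $\int_{B_{2r}}h_{2r}\lesssim r$. For $|y|<3r/2$ we use $h_{2r}(y)\le e^{-\kappa r/2}$ and $\int S\le K$. This proves \eqref{e:newman}.
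\end{proof}

\begin{lemma}\label{lem:rec}
For $r\ge C$, we have $\delta(11r)\lesssim(r\delta(r))^{1/2}\delta(r)+e^{-\kappa r/2}$.
\end{lemma}

\begin{proof}
Let $B=B_{3r}$, $R=11r$, and $m^h(Y)=\E_h[Y(0)|Y_{B^c}]$. This is increasing in $Y$ and $h$, and depends on $h$ only through its values on $B$. For $0\le h\le h_r$ we have $\E_h(m^h)^2\lesssim1$, because $m^h=h(0)+\E_h[b(Y)(0)|Y_{B^c}]$ and $|b(Y)(0)|\lesssim\|Y\|_0$. Comparing the drifts in $B$ by \eqref{e:lip} shows that
\begin{equation}\label{e:dom}
C_*\|1_{B^c}(Y-Y')\|_0\le se^{-\kappa\rho}\quad\Longrightarrow\quad m^h(Y')\le m^{h+sh_\rho}(Y).
\end{equation}
Call $Y$ \emph{good} if $C_*\|1_{B^c}Y\|_0\le\frac14e^{-\kappa r}$ and $C_*\|1_{B_{10r}^c}Y\|_0\le\frac12e^{-4\kappa r}$, and \emph{bad} otherwise. By \eqref{e:mom} and \eqref{e:coup}, bad configurations have probability $O(e^{-\kappa r})$ under both $\pi$ and $\pi_{h_R}$.

If $Y,Y'$ are good, then \eqref{e:dom} and $h_R\le h_r/2$ give $m^{h_R}(Y')\le m^{h_r}(Y)$. We average over good $Y\sim\pi$, using $\E_\pi m^{h_r}\le\E_{h_r}m^{h_r}=\delta(r)$, and $m^{h_r}\ge m^0$ on the bad set. Since $m^0$ is odd, we obtain for all good $Y,Y'$
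\begin{equation}\label{e:osc}
m^{h_R}(Y')-m^0(Y)\le4\delta(r)+Ce^{-\kappa r/2}.
\end{equation}

By Pinsker's inequality and Lemma~\ref{lem:entropy}, we can couple $Y\sim\pi$ and $Y'\sim\pi_{h_R}$ so that they agree on $B_{10r}$ except with probability $O((r\delta(r))^{1/2})$. If they agree there and both are good, then \eqref{e:dom} with $\rho=4r$ gives $m^{h_R}(Y')\le m^a(Y)$ for the constant field $a=2e^{-\kappa r}$. Moreover $m^a\ge m^0$, and $\E_\pi(m^a-m^0)\le\E_aY(0)\le2Ka$ by \eqref{e:const}. Now write $\delta(R)=\E[m^{h_R}(Y')-m^0(Y)]$. Use the last bound when both are good and agree, \eqref{e:osc} when both are good and disagree, and the Cauchy--Schwarz inequality when one is bad.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:static}]
The function $x(r)=r\delta(r)$ satisfies $x(11r)\le Cx(r)^{3/2}+Cre^{-\kappa r/2}$. Given $p$, choose $\eta$ with $C\eta^{1/2}\le\frac1211^{-p}$, then $r_0$ large, and then $r\le r_1$ from Lemma~\ref{lem:onescale}. By induction $x(11^kr)\le\eta11^{-pk}$ for all $k$. The claim follows since $\delta$ is monotone.
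\end{proof}

\subsection{Relaxation of the dynamics}

We call a quantity \emph{negligible} if it is at most $C_pT^{-p}$ for every $p$.

\begin{proposition}\label{prop:mix}
There is a negligible $\vartheta(T)$ such that the solutions from any $Y_0,Y_0'$ satisfy
\[
\E|Y'_T(y)-Y_T(y)|^2\lesssim e^{-2T}|Y'_0(y)-Y_0(y)|^2+\vartheta(T)\big(1+\|Y_0\|_y^2+\|Y'_0\|_y^2\big).
\]
\end{proposition}

Fix an integer $a_0\ge K/c_0+2$. In the rest of this subsection $Y_t$ is the stationary solution, and $Y_t^+$ is the solution from $Y_0+a_0$. By \eqref{e:diss}, $0\le Y^+_t-Y_t\le a_0$ for all $t$, and $Y^+_{\tau_0}-Y_{\tau_0}\le a_0-1$ for a fixed $\tau_0$. In particular the law of $Y_t^+$ decreases stochastically in $t$. Let $f(Y)=b(Y)(0)$, and define the nonincreasing functions
\[
d(t)=\E Y_t^+(0),\qquad\bar d(t)=\E f(Y^+_t),\qquad d_*(t)=d(t)+e^{-t}.
\]
Since $d'=\bar d-d$, we have
\begin{equation}\label{e:dd}
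0\le\bar d\le d\le a_0,\qquad d(2t)\le\bar d(t)+a_0e^{-t}.
\end{equation}

\begin{lemma}\label{lem:sandwich}
There is $c_1\in(0,1)$ such that the solution from any deterministic $Y_0'$ satisfies
\[
|P_Tf(Y'_0)|\lesssim d_*(c_1T)(1+\|Y_0'\|_0),\qquad\E\|Y'_T-Y_T\|_x^2\lesssim d_*(c_1T)(1+\|Y'_0\|_x^2).
\]
\end{lemma}

\begin{proof}
Let $s=(1-c_1)T$ and $D_0=Y_0'-Y_0$. Write $Y'_s-Y_s=e^{-s}D_0+X_s$, and let $\bar X$ be $X_s$ truncated to $[-a_0,a_0]$. By \eqref{e:diss} and \eqref{e:norms}, $\|Y'_s-Y_s-\bar X\|_x\le2e^{-c_0s}\|D_0\|_x$. Let $\bar Y$ be the solution started at time $s$ from $Y_s+\bar X$. For $c_1$ small, \eqref{e:speed} gives $\|Y'_T-\bar Y_T\|_x\le2e^{-c_1T}\|D_0\|_x$.

Both $\bar Y_T$ and $Y_T$ lie between the solutions started at time $s$ from $Y_s\pm a_0$. The difference of these two is at most $2a_0$, and since $U$ is even its mean at each site is $2d(c_1T)$. Thus $\E|f(\bar Y_T)-f(Y_T)|\le2\bar d(c_1T)$ and $\E|\bar Y_T-Y_T|_{2,x}^2\lesssim d(c_1T)$. We conclude by \eqref{e:mom} and $\E f(Y_T)=0$.
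\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mix}]
It suffices to show that $d_*$ is negligible. The claim then follows from Lemma~\ref{lem:sandwich}, \eqref{e:lip}, and $D_T=e^{-T}D_0+\int_0^Te^{-(T-s)}\delta b_s\,ds$.

For $R\ge1$ let $B=\{h_R<a_0\}$, so that $|B|\lesssim R^2$. By \eqref{e:coup} and monotonicity, for all $t$,
\begin{equation}\label{e:outside}
\E_\pi P_tf(Y+a_01_{B^c})\le\E_\pi P_tf(Y+h_R)\le\E_{h_R}P_tf\le\E_{h_R}f\le\delta(R).
\end{equation}

We first show that $d\to0$, at a rate depending only on $K,\kappa_0$. Let $\Xi(Y)=P_tf(Y+a_0)-P_tf(Y+a_0-1)$. Then $0\le\Xi\lesssim1$ and $\E_\pi\Xi\le\bar d(t)-\bar d(t+\tau_0)$. By monotonicity,
\[
P_tf(Y+a_0)-P_tf(Y+a_01_{B^c})\le\sum_{k=0}^{a_0-1}\Xi(Y-k1_B).
\]
The translate of $\pi$ by $v$ has a density with second moment at most $e^{C|v|_2^2}$, because $U(Y)-2U(Y+v)+U(Y+2v)\le C|v|_2^2$. With \eqref{e:outside} and the Cauchy--Schwarz inequality we get
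\[
\bar d(t)\le\delta(R)+e^{CR^2}\big(\bar d(t)-\bar d(t+\tau_0)\big)^{1/2}.
\]
One of the first $n$ decrements of $\bar d$ along $\tau_0\mathbb N$ is at most $a_0/n$. Hence $\bar d(n\tau_0)\le\delta(R)+e^{CR^2}n^{-1/2}$, and $d\to0$ by Proposition~\ref{prop:static} and \eqref{e:dd}.

Next let $t\ge1$ and $T=t/c_1$. By \eqref{e:revP} and Lemma~\ref{lem:sandwich}, $|\nabla P_{T+1}f(Y)|_2\lesssim d_*(t)(1+\|Y\|_0)$. Let $D=Y_t^+-Y_t$. Then $Y_t^+-1_BD\le Y_t+a_01_{B^c}$ and $\E|1_BD|_2^2\lesssim R^2d(t)$. So by \eqref{e:outside},
\[
\bar d(t+T+1)=\E P_{T+1}f(Y_t^+)\le\delta(R)+CR\,d_*(t)^{3/2}.
\]
For $d_*(t)\le1$ choose $R=d_*(t)^{-1/4}$, and use Proposition~\ref{prop:static} with $p=5$ and \eqref{e:dd}. This gives $d_*(\lambda t)\lesssim d_*(t)^{5/4}$ with $\lambda=4+2/c_1$. Since $d_*\to0$, iteration gives stretched exponential decay.
\end{proof}

\subsection{A log-Harnack inequality with small constant}

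Let $T$ be large, $M=T^{10}$ and $r=C_1T$. The constant $C_1$ is chosen so large that the factors $e^{CT-\kappa r}$ arising below from \eqref{e:speed} are at most $e^{-2T}$. For $Y,D\in\R^\Lambda$ put
\[
a_i=|1_{Q_i}D|_2,\qquad w_i(Y)=\max_{|y-x_i|\le r}\|Y\|_y .
\]
From now on $F$ is smooth with bounded derivatives, and takes values in a compact subset of $(0,\infty)$.

\begin{proposition}\label{prop:LH}
For $T\ge C$ and all $Y,D,F$,
\[
P_T\log F(Y+D)\le\log P_TF(Y)+CT^{-8}\sum_i\big[a_i^2+w_i(Y)^{1/2}(a_i^2\wedge1)\big].
\]
\end{proposition}

The main case is that of a small $D$, where a bound quadratic in $D$ is needed.

\begin{lemma}\label{lem:grad}
Suppose that $a_i\le1/M$ for all $i$, and that $w_i(Y)\le2M^4$ whenever $a_i\ne0$. Then for $T\ge C$, at the point $Y$,
\[
(D,\nabla P_TF)\le\tfrac12\big[P_T(F\log F)-P_TF\log P_TF\big]+CM^{-1}|D|_2^2\,P_TF .
\]
\end{lemma}

\begin{proof}
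We may assume $P_TF(Y)=1$. Let $Y_t$ be the solution from $Y$, let $\Pb$ be the law of $W$, and let $\Qb=F(Y_T)\Pb$. We use two standard facts about the F\"ollmer drift \cite{Lehec}. First, under $\Qb$ we have $W_t=\bar W_t+\int_0^tu_s\,ds$, where $\bar W$ is a Brownian motion, $u$ is adapted, and
\[
\bar J:=\E_\Qb\int_0^T|u_t|_2^2\,dt=2P_T(F\log F)(Y).
\]
Second, a Brownian motion with an adapted drift $v$ has relative entropy at most $\frac12\E\int|v_t|_2^2\,dt$.

Let $\tau=1/M$, $e_i=1_{Q_i}D/a_i$ and $\xi_i=(e_i,W_\tau)/\sqrt\tau$. Girsanov's formula for the perturbation $(1-t/\tau)_+D$ of the path gives
\begin{equation}\label{e:bismut}
\begin{split}
(D,\nabla P_TF(Y))&=\frac1{\sqrt2}\,\E_\Qb\int_0^\tau\Big(\frac D\tau-\Big(1-\frac t\tau\Big)\He U(Y_t)D,\ dW_t\Big)\\
&\le C(\tau\bar J)^{1/2}|D|_2+\tau^{-1/2}\sum_ia_i|\E_\Qb\xi_i| .
\end{split}
\end{equation}
Define the local energies
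\[
\omega_i=e^{-\kappa(|\cdot-x_i|-2r)_+},\qquad J_i=\int_0^T|\omega_iu_t|_2^2\,dt,\qquad\bar J_i=\E_\Qb J_i .
\]
Then $\sum_i\bar J_i\lesssim T^2\bar J$ and $\E_\Qb\xi_i^2\lesssim1+\bar J_i$. We claim that, for a negligible $\eta$,
\begin{equation}\label{e:claim}
|\E_\Qb\xi_i|\lesssim(\eta\bar J_i)^{1/2}+\bar J_i .
\end{equation}
Given this, the last term of \eqref{e:bismut} is at most $C(M\eta\bar J)^{1/2}T|D|_2+CM^{-1/2}T^2\bar J$. So \eqref{e:bismut} is at most $\bar J/4+CM^{-1}|D|_2^2$ for large $T$, which is the assertion.

To prove \eqref{e:claim}, consider the reflection $W_t\mapsto W_t-2\xi_ie_i(t\wedge\tau)/\sqrt\tau$. It preserves $\Pb$ and changes the sign of $\xi_i$. Let $Y'$ be the solution with the reflected noise, and set
\[
\Delta=Y'_{T-1}-Y_{T-1},\qquad\rho=|1_{|\cdot-x_i|\le r}\Delta|_2+e^{-T}|\xi_i| .
\]
As in \eqref{e:speed}, $|e^{\kappa|\cdot-x_i|}(Y'_t-Y_t)|_2\lesssim e^{Ct}|\xi_i|$. Hence $|\omega_i^{-1}\Delta|_2\lesssim\rho$. After time $\tau$ the two solutions have the same noise. Proposition~\ref{prop:mix}, applied from time $\tau$, and the assumption on $w_i$ show that $\E\rho^2\le\eta^4$ for a negligible $\eta\ge e^{-T/2}$. Let $\chi=1\wedge(\rho/\eta-1)_+$. This cut-off is invariant under the reflection, and $\Pb(\chi\ne0)\le\eta^2$. We treat $\xi_i\chi$ and $\xi_i(1-\chi)$ separately.

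\emph{The term $X=\xi_i\chi$.} We regard $X$ as a function of the noise. Let $\tilde W_t=\bar W_t+\int_0^t1_{|\cdot-x_i|\le2r}u_s\,ds$. Replacing $W$ by $\tilde W$ does not change $\xi_i$. By Gronwall's lemma with the weight $e^{-\kappa(|\cdot-x_i|-r)_+}$, it changes $\rho$ by at most $e^{-T}J_i^{1/2}$. Therefore
\[
\E_\Qb|X(W)-X(\tilde W)|\le\eta\,\E_\Qb[|\xi_i|J_i^{1/2}]\lesssim\eta(\bar J_i^{1/2}+\bar J_i).
\]
The law of $\tilde W$ under $\Qb$ has entropy at most $\bar J_i/2$ relative to $\Pb$. Under $\Pb$, $X$ is centred and $\E X^2e^{|X|}\lesssim\eta$, so $\log\E e^{sX}\lesssim\eta s^2$ for $|s|\le1$. The entropy inequality, optimised over $s$, gives $|\E_\Qb X(\tilde W)|\lesssim(\eta\bar J_i)^{1/2}+\bar J_i$.

\emph{The term $\xi_i(1-\chi)$.} Let $g=P_1F$. Using the reflection twice,
\begin{equation}\label{e:refl}
\begin{split}
|\E_\Qb\xi_i(1-\chi)|&=\tfrac12\big|\E[(g(Y_{T-1})-g(Y'_{T-1}))\xi_i(1-\chi)]\big|\\
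&\le\E_\Qb\Big[\Big(1-\frac{g(Y'_{T-1})}{g(Y_{T-1})}\Big)_+|\xi_i|(1-\chi)\Big].
\end{split}
\end{equation}
Condition on the noise up to time $T-1$, write $\E'_\Qb$ for the conditional expectation, and suppose $\chi\ne1$. For $t\in[T-1,T]$, the path $Y_t+(T-t)\Delta$ goes from $Y'_{T-1}$ to $Y_T$. It solves \eqref{e:sde} with noise $dW_t-v_t\,dt$, where
\[
\sqrt2\,v_t=\Delta+\nabla U(Y_t)-\nabla U(Y_t+(T-t)\Delta).
\]
By \eqref{e:lip}, $|\omega_i^{-1}v_t|_2\lesssim\rho\le2\eta$. By Girsanov's formula, the ratio in \eqref{e:refl} equals $\E'_\Qb[Ze^\Theta]$, where
\[
Z=\exp\Big(\int_{T-1}^T(v_t,d\bar W_t)-\frac12\int_{T-1}^T|v_t|_2^2\,dt\Big),\qquad\Theta=\int_{T-1}^T(v_t,u_t)\,dt .
\]
Here $\E'_\Qb Z=1$, $\E'_\Qb Z^2\lesssim1$ and $|\Theta|\lesssim\eta J_i^{1/2}$. Thus
\[
1-\E'_\Qb[Ze^\Theta]=\E'_\Qb[Z(1-e^\Theta)]\le\E'_\Qb[Z|\Theta|]\lesssim\eta(\E'_\Qb J_i)^{1/2}.
\]
So \eqref{e:refl} is $O(\eta(\bar J_i^{1/2}+\bar J_i))$, and \eqref{e:claim} follows.
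\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:LH}]
Write $D=D^1+D^2+D^3+D^4$ by sorting the cells into four classes:
\begin{align*}
&(1)\ \ w_i\le M^4,\ a_i^2\le M^{-2};&&(2)\ \ w_i>M^4,\ a_i^2\le M;\\
&(3)\ \ w_i\le M^4,\ M^{-2}<a_i^2\le M;&&(4)\ \ a_i^2>M.
\end{align*}
Let $Y^k=Y+D^1+\dots+D^k$. Adding any part of $D^1+D^2+D^3$ to $Y$ changes each $w_i$ by $O(M^{1/2})$.

For the first class we integrate Lemma~\ref{lem:grad}, as in \cite{ATW}. The lemma, applied to $F^{2-s}$, shows that $(2-s)^{-1}\log P_TF^{2-s}(Y+sD^1)$ has derivative at most $CM^{-1}|D^1|_2^2$ for $s\in[0,1]$. Hence
\begin{equation}\label{e:step1}
\log P_TF(Y^1)\le\tfrac12\log P_TF^2(Y)+CM^{-1}|D^1|_2^2 .
\end{equation}
For the second class, \eqref{e:harnack} and Jensen's inequality give
\begin{equation}\label{e:step2}
\log P_TF(Y^2)\le\tfrac12\log P_TF^2(Y^1)+C|D^2|_2^2,\qquad|D^2|_2^2\le M^{-1}\sum_iw_i^{1/2}(a_i^2\wedge1).
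\end{equation}

For $k=3,4$, let $\Delta^k$ be the difference at time $T-1$ of the solutions from $Y^k$ and $Y^{k-1}$. Let $n_k$ be the number of cells in class $k$, and let $\Omega_k$ be the set of points within distance $r$ of one of their $x_i$. By \eqref{e:speed}, with the weight $e^{\kappa\dist(\cdot,\supp D^k)}$, we have $|1_{\Omega_k^c}\Delta^k|_2\lesssim e^{-T}|D^k|_2$. On $\Omega_3$ we use Proposition~\ref{prop:mix}, and on $\Omega_4$ we use \eqref{e:diss}:
\[
\E|\Delta^3|_2^2\lesssim e^{-T}|D^3|_2^2+\vartheta(T-1)M^8T^2n_3,\qquad|\Delta^4|_2^2\lesssim e^{-c_0T}|D^4|_2^2+T^2n_4 .
\]
Since $n_3\le M^2|D|_2^2$ and $n_4\le M^{-1}|D|_2^2$, both are $O(T^{-8}|D|_2^2)$. The log-Harnack inequality \eqref{e:harnack} for the last unit of time, and Jensen's inequality, now give
\begin{equation}\label{e:step3}
P_T\log F(Y+D)\le\log P_TF(Y^2)+CT^{-8}|D|_2^2 .
\end{equation}
To conclude, apply \eqref{e:step3} and \eqref{e:step2} to $F^{1/4}$, and \eqref{e:step1} to $F^{1/2}$.
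\end{proof}

\subsection{Proof of Theorem~\ref{thm:crit}}

The large-field term in Proposition~\ref{prop:LH} is controlled by an integration by parts.

\begin{lemma}\label{lem:lyap}
Let $\mu=F\pi$ be a probability measure and $v=\nabla\log F$. For Lipschitz $g:\R^\Lambda\to[0,1]$,
\[
\E_\mu[\|Y\|_x\,g^2]\lesssim\E_\mu\big[g^2+|\nabla g|_2^2+|v|_{2,x}^2\big].
\]
\end{lemma}

\begin{proof}
Let $N(Y)=\E\|Y+\xi\|_x$, where $\xi$ is white noise. This function is smooth and convex, and $|(\nabla N,f)|\le\|f\|_x\lesssim|f|_{2,x}$. Gaussian integration by parts gives $\operatorname{div}\nabla N\le\E\|\xi\|_x\lesssim1$. By convexity, $(\nabla N,Y)\ge N(Y)-N(0)\ge\|Y\|_x-C$. Since $b(0)=0$, \eqref{e:lip} gives $(\nabla N,b(Y))\le K+(1-c_0)\|Y\|_x$. Thus $(\nabla N,\nabla U)\ge c_0\|Y\|_x-C$. The lemma now follows from
\[
\E_\mu[g^2(\nabla N,\nabla U)]=\E_\mu\big[g^2\operatorname{div}\nabla N+2g(\nabla N,\nabla g)+g^2(\nabla N,v)\big].\qedhere
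\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
By approximation, it suffices to consider $F$ as above with $\E_\pi F=1$. Let $F_t=P_tF$, $\mu_t=F_t\pi$ and $v_t=\nabla\log F_t$. Put
\[
H_t=\ent_\pi F_t,\qquad I_t=\E_{\mu_t}|v_t|_2^2,\qquad G_t=\E_{\mu_t}|\nabla v_t|_{\rm HS}^2,\qquad\mathcal I=I_0+\int_0^\infty(1+t)^5I_t\,dt .
\]
By the qualitative assumption on $U$, $I_t$ decays exponentially at some rate, so $\mathcal I<\infty$. We have $H_t'=-I_t$ and, by the Bakry--\'Emery identity \cite[Section~5.7]{BGL},
\[
I_t'=-2G_t-2\E_{\mu_t}(v_t,\He U\,v_t)\le-2G_t+CI_t .
\]
Hence $I_t\le e^{Ct}I_0$ and $\int_0^\infty(1+t)^2G_t\,dt\lesssim\mathcal I$. Since $H_0\le\mathcal I$, it is enough to show that $\mathcal I\lesssim I_0$.

Following \cite{OV}, let $Z_0\sim\mu_0$ and $\dot Z_t=-v_t(Z_t)$, so that $Z_t\sim\mu_t$. Then $Z_t$ converges in $L^2$ to some $Z_\infty\sim\pi$, and
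\begin{equation}\label{e:OV}
\E|Z_t-Z_\infty|_2^2\le\Big(\int_t^\infty I_s^{1/2}\,ds\Big)^2\lesssim(1+t)^{-4}\mathcal I .
\end{equation}
Apply Proposition~\ref{prop:LH} to $F_T$, with $Y=Z_\infty$ and $D=Z_0-Z_\infty$. We have $\E P_T\log F_T(Z_0)=H_T$, and $\E\log P_TF_T(Z_\infty)\le0$ by Jensen's inequality. So
\begin{equation}\label{e:HT}
H_T\lesssim T^{-8}\Big(\mathcal I+\sum_i\E\big[w_i(Z_\infty)^{1/2}(a_i^2\wedge1)\big]\Big).
\end{equation}

Let $s_i(t)=|1_{Q_i}v_t(Z_t)|_2$, so that $a_i\le\int_0^\infty s_i\,dt$. Let $\Phi(s)=s^2$ for $s\le1$ and $\Phi(s)=2s-1$ for $s\ge1$. This function is convex, $s^2\wedge1\le\Phi(s)\le2s(s\wedge1)$, and $\Phi(\lambda s)\le\lambda^2\Phi(s)$ for $\lambda\ge1$. Jensen's inequality for the measure $(1+t)^{-2}dt$ gives
\[
w_i^{1/2}(a_i^2\wedge1)\le\int_0^\infty(1+t)^2w_i^{1/2}\Phi(s_i)\,dt\le\int_0^\infty(1+t)^2\big[s_i^2+w_i\,(s_i^2\wedge1)\big]dt .
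\]
By \eqref{e:norms}, $w_i(Z_\infty)\lesssim\sum_k\|Z_\infty\|_{x_k}$, where $k$ runs over the $O(T^2)$ indices with $|x_k-x_i|\le r+C$. Moreover
\[
\|Z_\infty\|_{x_k}(s_i^2\wedge1)\lesssim\|Z_t\|_{x_k}(s_i^2\wedge1)+|Z_t-Z_\infty|_{2,x_k}^2+s_i^2 .
\]
We bound the first term by Lemma~\ref{lem:lyap} with $g=|1_{Q_i}v_t|_2\wedge1$, for which $|\nabla g|_2\le|1_{Q_i}\nabla v_t|_{\rm HS}$. Summing over $i$ and $k$, and using \eqref{e:OV}, the sum in \eqref{e:HT} is at most
\[
CT^2\int_0^\infty(1+t)^2\big(I_t+G_t+\E|Z_t-Z_\infty|_2^2\big)dt\lesssim T^2\mathcal I .
\]
Thus $H_T\lesssim T^{-6}\mathcal I$ for all $T\ge C$. Integrating by parts,
\[
\int_T^\infty(1+t)^5I_t\,dt=(1+T)^5H_T+5\int_T^\infty(1+t)^4H_t\,dt\le CT^{-1}\mathcal I .
\]
Fix $T$ so that $C/T\le1/2$. Then $\mathcal I\le2I_0+2\int_0^T(1+t)^5e^{Ct}I_0\,dt\lesssim I_0$.
\end{proof}

\section{Application to the continuum sine-Gordon model}
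\label{sec:sg}

\subsection{Reduction to estimates at a small scale}

Write $\nu=\nu_{\eps,L}$, and for $t>0$ and $h\in\R^\Lambda$ define
\[
G_t=(1+tA)^{-1},\quad C_t=tG_t,\quad e^{-V_t(\psi)}=\E_{C_t}e^{-V_0(\psi+\zeta)},\quad\nu_{t,h}\propto e^{(h,\varphi)-|\varphi|_2^2/2t}\nu ,
\]
where $\E_{C_t}$ is the centred Gaussian expectation in $\zeta$ with covariance $C_t$. The mean of $\nu_{t,h}$ is $M_t(C_th)$, where $M_t(\psi)=\psi-C_t\nabla V_t(\psi)$.

Let $\pi$ be the law of $Y=t^{-1/2}\varphi+\xi$, with $\varphi\sim\nu$ and $\xi$ an independent white noise. Given $Y$, the law of $\varphi$ is $\nu_{t,Y/\sqrt t}$. In the notation of Section~\ref{sec:intro-crit},
\begin{equation}\label{e:Ub}
U(Y)=\tfrac12(Y,(1-G_t)Y)+V_t(\sqrt t\,G_tY),\qquad b(Y)=t^{-1/2}\E[\varphi|Y]=t^{-1/2}M_t(\sqrt t\,G_tY).
\end{equation}

\begin{proposition}\label{prop:uv}
Let $0<\beta<8\pi$, $m>0$ and $z\in\R$. There are $t_-,K,\kappa_0>0$ depending only on $\beta,z,m$ such that for all $\eps\le1\le L$ there is $t\in[t_-,1]$ with the following properties. Every $\nu_{t,h}$ satisfies $\mathrm{LSI}(1/2t)$, and the map $b$ in \eqref{e:Ub} satisfies \textup{(A2)}.
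\end{proposition}

We also need the following two-step decomposition of the entropy; compare \cite{BB19}.

\begin{lemma}\label{lem:twostep}
Let $\varphi\sim\mu$ and $y=\varphi+\sigma\xi$. If all conditional laws of $\varphi$ given $y$ satisfy $\mathrm{LSI}(\gamma_1)$, and the law of $y$ satisfies $\mathrm{LSI}(\gamma_2)$, then $\mu$ satisfies $\mathrm{LSI}(\gamma)$ with $1/\gamma=1/\gamma_1+1/(\sigma^4\gamma_1^2\gamma_2)$.
\end{lemma}

\begin{proof}
Let $\bar F=\E[F|y]$. Then $\ent F=\E\ent(F|y)+\ent\bar F$ and $\nabla\bar F=\sigma^{-2}\cov(F,\varphi|y)$. The Herbst argument and the entropy inequality give $|\cov(F,\varphi|y)|_2^2\le2\gamma_1^{-1}\bar F\ent(F|y)$. Hence $|\nabla\sqrt{\bar F}|_2^2\le\sigma^{-4}\gamma_1^{-2}\E[|\nabla\sqrt F|_2^2\,|\,y]$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
Take $t$ from Proposition~\ref{prop:uv}, which gives (A2). The function $U$ is even and translation invariant, and $V_t$ is smooth and periodic in each variable. The derivative of $b$ is $t^{-1}\cov(\varphi|Y)$. Its entries are nonnegative by the FKG inequality for $\nu_{t,h}$, so (A1) holds. By periodicity of $V_t$,
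\[
b(Y+p)=b(Y)+\frac p{1+tm^2}\qquad\text{for the constant }p=\frac{2\pi(1+tm^2)}{\sqrt{\beta t}} .
\]
With (A1), this gives (A3). Finally, $\pi$ is $(1+\chi/t)$-subgaussian. So Theorem~\ref{thm:crit} applies, and Lemma~\ref{lem:twostep} with $\sigma^2=t$ gives the inequality for $\nu$. The converse is the Herbst argument \cite[Section~5.4]{BGL}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We recall the argument of \cite{FP}. For $z\le0$, expanding the exponential writes $e^{-V_0}$ as an absolutely convergent combination of characters $e^{i(q,\varphi)}$ with nonnegative coefficients. These have positive Gaussian expectations, so $\E_{A^{-1}}e^{-V_0(\psi+\zeta)}$ is maximal at $\psi=0$. Therefore
\[
\E_\nu e^{(f,\varphi)}=e^{\frac12(f,A^{-1}f)}\,\frac{\E_{A^{-1}}e^{-V_0(A^{-1}f+\zeta)}}{\E_{A^{-1}}e^{-V_0(\zeta)}}\le e^{|f|_2^2/2m^2},
\]
and Theorem~\ref{thm:equiv} applies with $\chi=m^{-2}$.
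\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Let $d$ be the distance between the supports. The case $d=0$ follows from the subgaussian bound. For $d>0$ the correlation equals $t\cov_\pi(F,G)$, with $F=(f,Y)$ and $G=(g,Y)$, and
\[
\cov_\pi(F,G)=\cov_\pi(P_sF,P_sG)+2\int_0^s\E_\pi(\nabla P_{s'}F,\nabla P_{s'}G)\,ds' .
\]
The first term is $O(e^{-cs}|f|_2|g|_2)$ by the spectral gap of $\pi$. By \eqref{e:speed} and duality, with the weights $e^{\pm\kappa\dist(\cdot,\supp f)}$, the integrand is at most $e^{2Cs'-\kappa d}|f|_2|g|_2$. Take $s=\kappa d/4C$.
\end{proof}

\subsection{Scales and norms}

The rest of this section proves Proposition~\ref{prop:uv}. Let $\theta=2-\beta/4\pi>0$, and fix $\alpha\in(1-\theta/2,1)$. From now on $\lesssim$ hides constants depending only on $\beta$. We will choose a large scale ratio $R$, with $R\ge4$ and $R^\theta\ge4$, and $C_R$ denotes constants that also depend on $R$. After that we choose $\ell_*\le\min\{1/10,1/m\}$ so that $|z|\ell_*^\theta$ is small in terms of $R$ and $\beta$. Set
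\[
\ell_j=\eps R^j,\qquad\lambda_j=|z|\ell_j^\theta,\qquad t_0=0,\qquad t_j=\ell_j^2\quad(j\ge1).
\]
Until the last paragraph of the section we assume $\ell_1\le\ell_*$, and let $n$ be the largest index with $\ell_n\le\ell_*$. Define
\[
F_j=\nabla V_{t_j},\qquad\Gamma_j=C_{t_{j+1}}-C_{t_j}=(t_{j+1}-t_j)G_{t_j}G_{t_{j+1}} .
\]

Let $B(y,\ell)$ be the closed ball in $\Lambda$, and $\nabla_\eps$ the lattice gradient. We use local H\"older and Sobolev norms at scale $\ell=\ell_j$:
\[
[f]_{j,y}=\max_{B(y,\ell)}|f|+\max_{u\ne v\in B(y,\ell)}\frac{|f(u)-f(v)|}{(|u-v|/\ell)^\alpha},\qquad\langle g\rangle_{j,y}=\sum_{k=0}^2\ell^{k-1}|1_{B(y,\ell)}\nabla_\eps^kg|_2 .
\]
Their weighted versions are
\[
|f|_{j,x}=\max_ye^{-\kappa_0|x-y|/\ell_j}[f]_{j,y},\qquad\hn g_{j,x}=\max_ye^{-\kappa_0|x-y|/\ell_j}\langle g\rangle_{j,y}.
\]
Note that $|f|_{j,x}\le|f|_{j+1,x}$. For a matrix $T$, let
\[
\|T\|_j=\sup\big\{|(f,Tg)|:\ x\in\Lambda,\ \supp f\subset B(x,\ell_j),\ |f|_{j,x}\le1,\ \hn g_{j,x}\le1\big\}.
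\]
For a vector field $F$ on $\R^\Lambda$, let $\|F\|_j=\sup_\psi\|DF(\psi)\|_j$. At scale $j$ we use a partition of unity $(\chi_i)$ with bounded overlap, where $\chi_i$ is supported in $B(y_i,\ell_j)$ and $\ell_j^k|\nabla_\eps^k\chi_i|\lesssim1$ for $k\le2$. The following facts are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:facts}
For a small absolute constant $\kappa_0>0$, the following hold for scales up to $n$.
\begin{itemize}
\item[(a)] $|g|_{j,x}\lesssim\hn g_{j,x}\lesssim\hn g_{j+1,x}$ and $\langle g-g(y)\rangle_{j,y}\lesssim R^{-\alpha}\hn g_{j+1,y}$.
\item[(b)] If $h$ and $\xi$ are supported in $B(y,\ell_j)$, and $\xi$ is $1$-subgaussian, then
\[
\ell_j\langle G_{t_j}h\rangle_{j,x}\lesssim e^{-4\kappa_0|x-y|/\ell_j}|h|_2,\qquad\ell_j\big(\E[G_{t_j}\xi]_{j,x}^2\big)^{1/2}\lesssim e^{-4\kappa_0|x-y|/\ell_j}.
\]
\item[(c)] The running coupling $z_j=z_\eps e^{-\beta C_{t_j}(0,0)/2}$ satisfies $\ell_j^2|z_j|\lesssim\lambda_j$.
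\item[(d)] For each $y$ there is $\eta:\Lambda\to[0,1]$ with $\eta=1$ on $B(y,\ell_j)$ such that, uniformly as $R\to\infty$,
\[
\hn{1-\eta}_{j,y}\lesssim e^{-c(\log R)^2},\qquad(\eta,\Gamma_j^{-1}\eta)\le\frac{2\pi+o(1)}{\log R}.
\]
\end{itemize}
\end{lemma}

\subsection{Estimates for Hessians}

The Hessian of a potential that is invariant under constant shifts annihilates constants. Part (iii) below is the resulting gain of two differences.

\begin{lemma}\label{lem:sym}
Let $j<n$, and let $T$ be symmetric with $\|T\|_j\le1$. Then
\begin{itemize}
\item[(i)] $\hn{\Gamma_jTf}_{j+1,x}\le C_R|f|_{j+1,x}$.
\end{itemize}
If moreover $T1=0$, then
\begin{itemize}
\item[(ii)] $|\Gamma_jTf|_{k,x}\le C_R|f|_{k,x}$ for $j<k\le n$;
\item[(iii)] $\|T\|_{j+1}\lesssim R^{2-2\alpha}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $h$ be supported in $B(y,\ell_j)$. By symmetry and Lemma~\ref{lem:facts}(b),
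\[
|(h,G_{t_j}Tf)|\le\sum_i|(\chi_if,TG_{t_j}h)|\lesssim\frac{|h|_2}{\ell_j}\sum_ie^{-\kappa_0|y_i-y|/\ell_j}[f]_{j,y_i}\lesssim\frac{|h|_2}{\ell_j}|f|_{j+1,y}.
\]
This bounds the local $L^2$ norms of $G_{t_j}Tf$. Now apply Lemma~\ref{lem:facts}(b) to $G_{t_{j+1}}$.

(ii) We may replace $f$ by $f-f(y)$. So (i) gives
\[
[\Gamma_jTf]_{j+1,y}\le C_R|f-f(y)|_{j+1,y}\le C_R(\ell_{j+1}/\ell_k)^\alpha|f|_{k,y}.
\]
The H\"older part of this bound controls the increments of $\Gamma_jTf$ over distances up to $\ell_{j+1}$. The supremum part controls those over distances between $\ell_{j+1}$ and $2\ell_k$.

(iii) Take $f,g,x$ as in the definition of $\|\cdot\|_{j+1}$, and let $f_i=f(y_i)$, $g_i=g(y_i)$. Expanding the products, and using symmetry and $T1=0$, one finds
\[
(f,Tg)=\sum_{i,k}\Big[\big(\chi_i(f-f_k),T\chi_k(g-g_i)\big)+\tfrac12(f_i-f_k)(g_i-g_k)(\chi_i,T\chi_k)\Big].
\]
A term vanishes unless $y_i$ or $y_k$ is in $B(x,2\ell_{j+1})$. Let $d=|y_i-y_k|/\ell_j$. By Lemma~\ref{lem:facts}(a), applied along a chain of $O(1+d)$ balls, each difference of $f$ or $g$ contributes a factor $O(R^{-\alpha}(1+d)e^{\kappa_0d/R})$. The matrix $T$ contributes $O(e^{-\kappa_0d})$. The sum is thus $O(R^2R^{-2\alpha})$.
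\end{proof}

\subsection{Induction on the scale}

Let $\bar F_j$ be the average of $F_j(\cdot+c)$ over constants $c\in[0,2\pi/\sqrt\beta]$. It is the gradient of a shift-invariant function, so $D\bar F_j$ is symmetric and annihilates constants. We will only control the derivative of $\bar F_j$, not its size. We therefore absorb its effect into the phase of the leading term. Define $S_j$, $\Psi_j$ and the leading term $F_j^*$ by
\begin{gather*}
S_j(\psi)+\Gamma_j\bar F_j(S_j(\psi))=\psi,\qquad\Psi_0=\mathrm{id},\qquad\Psi_{j+1}=\Psi_j\circ S_j,\\
F_j^*(\psi)=-2\sqrt\beta\,z_j\sin(\sqrt\beta\,\Psi_j(\psi)).
\end{gather*}

\begin{proposition}\label{prop:ind}
For $R$ large and then $\ell_*$ small, these maps are well defined for $j\le n$, and
\[
r_j:=\|F_j-F_j^*\|_j\le C_R\lambda_j^2\le\lambda_j .
\]
\end{proposition}

We have $r_0=0$. Let $j<n$ and assume $r_k\le\lambda_k$ for $k\le j$. Only this weaker bound is used below, so the constants $C_R$ do not change in the induction.

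The maps $S_k$ and $\Psi_k$ commute with constant shifts. Hence $F_k^*$ has shift average zero, and $\|\bar F_k\|_k\le r_k$. By Lemma~\ref{lem:sym}(ii), $\Gamma_k\bar F_k$ is $C_R\lambda_k$-Lipschitz in each norm $|\cdot|_{k',x}$ with $k'>k$. So $S_k$ is well defined by the contraction principle, and $DS_k=1+O(C_R\lambda_k)$ in these norms. Since the $\lambda_k$ grow geometrically,
\begin{equation}\label{e:Psi}
|D\Psi_kf-f|_{k,x}\le C_R\lambda_k|f|_{k,x}\qquad(k\le j+1).
\end{equation}
With Lemma~\ref{lem:facts}(c) this gives $\|F_j^*\|_j\lesssim\lambda_j$, and thus $\|F_j\|_j\lesssim\lambda_j$.

For $\psi\in\R^\Lambda$, let $\varphi$ have density proportional to $\exp(-V_{t_j}(\varphi)-\frac12(\varphi-\psi,\Gamma_j^{-1}(\varphi-\psi)))$. By the convolution property of Gaussian measures,
\begin{equation}\label{e:tower}
F_{j+1}(\psi)=\E F_j(\varphi),\qquad M_{t_{j+1}}(\psi)=\E M_{t_j}(\varphi),\qquad M_0=\mathrm{id}.
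\end{equation}

\begin{lemma}\label{lem:fluct}
One can realise $\varphi=S_j(\psi)+\zeta+e$, where $\zeta$ is centred Gaussian with covariance $\Gamma_j$, in such a way that $J=\partial\varphi/\partial\psi$ exists and
\[
\E|\zeta|_{j+1,x}^2\le C_R,\qquad\E\hn e_{j+1,x}^2\le C_R\lambda_j^2,\qquad\hn{Jg-g}_{j+1,x}\le C_R\lambda_j|g|_{j+1,x}.
\]
\end{lemma}

\begin{proof}
Take the stationary solutions of
\[
d\varphi=(\psi-\varphi-\Gamma_jF_j(\varphi))\,ds+(2\Gamma_j)^{1/2}dW,\qquad d\zeta=-\zeta\,ds+(2\Gamma_j)^{1/2}dW.
\]
They have the required laws, and the first equation is contractive by Lemma~\ref{lem:sym}(i). The bound on $\zeta$ follows from $\Gamma_j\le t_{j+1}G_{t_j}^2$ and Lemma~\ref{lem:facts}(b). Further,
\[
\dot e=-e-\Gamma_j(F_j-\bar F_j)(\varphi)-\Gamma_j\big(\bar F_j(\varphi)-\bar F_j(S_j(\psi))\big),\qquad\dot Jg=g-Jg-\Gamma_jDF_j(\varphi)Jg .
\]
The field $(F_j-\bar F_j)(\varphi)$ is the average of $F_j(\varphi)-F_j(\varphi+c)$ over bounded constants $c$. By Lemma~\ref{lem:sym}(i), the last two terms in $\dot e$ therefore have norm $\hn\cdot_{j+1,x}$ at most $C_R\lambda_j(1+|\zeta+e|_{j+1,x})$. Likewise the last term in $\dot Jg$ has norm at most $C_R\lambda_j|Jg|_{j+1,x}$. Both bounds follow from Duhamel's formula, since $C_R\lambda_j$ is small.
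\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ind}]
Write $F_j=F_j^*+\bar F_j+\tilde F_j$. Then $\tilde F_j$ has shift average zero and $\|\tilde F_j\|_j\le2r_j$. We insert the three terms into \eqref{e:tower}, and regard the expectations as vector fields in $\psi$.

\emph{The leading term.} The derivative of $\E F_j^*(\varphi)(y)$ in a direction $g$ is
\[
-2\beta z_j\,\E\big[\cos(\sqrt\beta\,\Psi_j(\varphi)(y))\,(D\Psi_j(\varphi)Jg)(y)\big].
\]
By \eqref{e:Psi} and Lemma~\ref{lem:fluct}, we may replace $\Psi_j(\varphi)(y)$ by $\Psi_{j+1}(\psi)(y)+\zeta(y)$, and $(D\Psi_jJg)(y)$ by $g(y)$. The error is at most $C_R|z_j|\lambda_j|g|_{j+1,y}$. The Gaussian average then gives $-2\beta z_{j+1}\cos(\sqrt\beta\,\Psi_{j+1}(\psi)(y))g(y)$. By \eqref{e:Psi}, this equals $(DF_{j+1}^*g)(y)$ up to an error of the same size. Hence
\begin{equation}\label{e:lead}
\|\E F_j^*(\varphi)-F^*_{j+1}\|_{j+1}\le C_R\lambda_j^2 .
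\end{equation}

\emph{The shift-invariant term.} Its derivative is $\E[D\bar F_j(\varphi)J]$. By Lemmas~\ref{lem:sym}(iii) and \ref{lem:fluct},
\begin{equation}\label{e:neutral}
\|\E\bar F_j(\varphi)\|_{j+1}\lesssim R^{2-2\alpha}r_j .
\end{equation}

\emph{The oscillating term.} We claim that
\begin{equation}\label{e:charged}
\|\E\tilde F_j(\varphi)\|_{j+1}\le(R^{\theta+o(1)}+C_R\lambda_j)\,r_j .
\end{equation}
Take $f,g,x$ as in the definition of $\|\cdot\|_{j+1}$. There are $O(R^2)$ indices $i$ with $\chi_if\ne0$. Fix one, and define $u$ by $r_ju(\varphi)=(\chi_if,\tilde F_j(\varphi))$. Then $|Du(\varphi)h|\lesssim\hn h_{j,y_i}$. Under constant shifts $u$ is periodic with average zero, so $|u|\lesssim1$. It suffices to bound the derivative of $\E u(\varphi)$ in the direction $g$ by $R^{-\beta/4\pi+o(1)}+C_R\lambda_j$.

With a smooth cut-off, write $g=g_1+g_2$, where $g_1$ is supported in $B(x,4\ell_{j+1})$ and $g_2$ vanishes on $B(x,3\ell_{j+1})$. The derivative in the direction $g_2$ is $\E[Du(\varphi)Jg_2]$, which is at most $Ce^{-cR}+C_R\lambda_j$ in absolute value.

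For $g_1$ we differentiate the density of $\varphi$, which gives $\cov(u(\varphi),(\Gamma_j^{-1}g_1,\varphi))$. Since
\begin{equation}\label{e:Ginv}
\Gamma_j^{-1}=\frac{(1+t_jA)(1+t_{j+1}A)}{t_{j+1}-t_j},
\end{equation}
we have $(g_1,\Gamma_j^{-1}g_1)\lesssim1$ and $|(\Gamma_j^{-1}g_1,e)|\lesssim\hn e_{j+1,x}$. By Lemma~\ref{lem:fluct}, the covariance thus equals
\[
\E[u(S_j(\psi)+\zeta)Z]+O(C_R\lambda_j),\qquad Z=(\Gamma_j^{-1}g_1,\zeta),\qquad\E Z^2\lesssim1 .
\]
Take $\eta$ from Lemma~\ref{lem:facts}(d) with $y=y_i$, and let $\sigma^{-2}=(\eta,\Gamma_j^{-1}\eta)$. Then $\sigma^2\ge(1-o(1))(\log R)/2\pi$, and $\sigma\lesssim R$ by \eqref{e:Ginv}. Decompose $\zeta=\xi\eta+\zeta^\perp$, where $\xi=\sigma^2(\Gamma_j^{-1}\eta,\zeta)$ is a Gaussian variable of variance $\sigma^2$ that is independent of $\zeta^\perp$. Accordingly $Z=s\xi+Z^\perp$, with $s^2\sigma^2+\E(Z^\perp)^2\lesssim1$.

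Replacing $\xi\eta$ by the constant field $\xi$ in the argument of $u$ costs $O(\sigma e^{-c(\log R)^2})$. After this replacement, $u$ is a bounded function of $\xi$ with period $2\pi/\sqrt\beta$ and no zero Fourier mode. Integrating over $\xi$ mode by mode bounds the expectation by
\[
C\sum_{q\ge1}(1+q\sigma)e^{-\beta q^2\sigma^2/2}\le R^{-\beta/4\pi+o(1)}.
\]
This proves \eqref{e:charged}.

Adding \eqref{e:lead}, \eqref{e:neutral} and \eqref{e:charged}, and using $2-2\alpha<\theta$, we find
\[
r_{j+1}\le(R^{\theta+o(1)}+C_R\lambda_j)r_j+C_R\lambda_j^2\le\tfrac12R^{2\theta}r_j+C_R\lambda_j^2
\]
for $R$ large and then $\ell_*$ small. Since $\lambda_{j+1}^2=R^{2\theta}\lambda_j^2$, the bound $r_j\le2C_RR^{-2\theta}\lambda_j^2$ passes from $j$ to $j+1$. For $\ell_*$ small it implies $r_{j+1}\le\lambda_{j+1}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:uv}}

We take $t=t_n$, so that $t\ge(\ell_*/R)^2$. By \eqref{e:tower}, $DM_{t_{j+1}}(\psi)=\E[DM_{t_j}(\varphi)J]$. By Lemma~\ref{lem:fluct}, $|Jf|_{j,x}\le(1+C_R\lambda_j)|f|_{j+1,x}$. Hence, by induction,
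\begin{equation}\label{e:DM}
|(DM_{t_j}(\psi)f)(x)|\le(1+C_R\lambda_j)|f|_{j,x}\qquad(j\le n).
\end{equation}
With \eqref{e:Ub}, this gives $|b(Y+D)(x)-b(Y)(x)|\le2|G_tD|_{n,x}$. Define
\[
N_i(f)=c\max_ye^{\kappa_0|y-x_i|}[G_t1_{Q_i}f]_{n,y}.
\]
Since $\ell_n\le1$, we have $c|G_tD|_{n,x}\le\sum_ie^{-\kappa_0|x-x_i|}N_i(D)$. The cell $Q_i$ is covered by a bounded number of balls of radius $\ell_n$. So for $c$ small, Lemma~\ref{lem:facts}(a,b) gives the two required bounds on $N_i$. This proves (A2).

The covariance of $\nu_{t_j,h}$ is $DM_{t_j}C_{t_j}$, and its entries are nonnegative by FKG. Its operator norm is thus at most its largest row sum, which is at most $t_j(1+C_R\lambda_j)$ by \eqref{e:DM}.

Suppose that all $\nu_{t_j,h}$ satisfy $\mathrm{LSI}(1/a_jt_j)$ with $a_j\ge1$. By the Bakry--\'Emery criterion this holds with $a_1=1+C_R\lambda_1$. Apply Lemma~\ref{lem:twostep} to $\nu_{t_{j+1},h}$, with $\sigma^{-2}=(1-q)/t_j$ and $q=R^{-2}$. The conditional laws are of the form $\nu_{t_j,h'}$. The negative logarithm of the density of $y$ has Hessian
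\[
\sigma^{-2}-\sigma^{-4}\cov(\varphi|y)\ge\sigma^{-2}q/(1+C_R\lambda_j),
\]
and this is an admissible $\gamma_2$. The lemma gives the constant $qa_j+(1-q)a_j^2(1+C_R\lambda_j)$ at scale $j+1$, so we may take $a_{j+1}=a_j^2(1+C_R\lambda_j)$. Since $\lambda_{j+1}\ge4\lambda_j$, it follows that $\log a_n\le C_R\lambda_n$. Thus $a_n\le2$, as required.

It remains to consider $\eps>\ell_*/R$. Then $|z_\eps|$ is bounded, and we fix $t\le1$ with $4\beta|z_\eps|t\le1$ for all such $\eps$. The Hamiltonian of $\nu_{t,h}$ has Hessian $A$ plus a diagonal matrix that is at least $1/2t$. The Bakry--\'Emery criterion gives $\mathrm{LSI}(1/2t)$. Differentiating the Langevin equation of $\nu_{t,h}$ in $h$, and using the maximum principle, shows that the entries of the covariance are bounded by those of $(A+1/2t)^{-1}$. These are bounded and decay exponentially. Each cell contains a bounded number of sites, so (A2) holds with $N_i(f)=|1_{Q_i}f|_2$. \qed

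\appendix
\section{Resolvent estimates: proof of Lemma~\ref{lem:facts}}
\label{app}

We write $\ell=\ell_j$, $t=t_j$, $\ell'=\ell_{j+1}$ and $t'=t_{j+1}$, and recall that $m\ell_n\le1$.

(a) Interpolate $g$ and $\nabla_\eps g$ bilinearly. On slightly enlarged balls, apply the embeddings $H^1\subset L^p$ to $\nabla_\eps g$ and $W^{1,p}\subset C^\alpha$ to $g$, with $1-2/p=\alpha$. This gives the first bound. At scale $\ell'$, the same embeddings and H\"older's inequality show that the terms $k=0,1$ of $\langle g-g(y)\rangle_{j,y}$ are $O(R^{-\alpha}\hn g_{j+1,y})$. The term $k=2$ gains $R^{-1}$ by definition. The other two bounds follow.

(b) For $j=0$ we have $G_0=1$, and all local norms are equivalent. For $j\ge1$, rescale so that $\ell=1$. By the Fourier transform, $G_t$ is bounded from $L^2$ to the lattice space $H^2$. Let $\rho$ be the distance to $y$, mollified at unit scale. Conjugation by $e^{4\kappa_0\rho}$ changes $1+tA$ by an operator of norm $O(\kappa_0)$ from $H^2$ to $L^2$. For small $\kappa_0$ the conjugated operator still has a bounded inverse, which is the first bound.

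Now use (a) with an exponent $\alpha'\in(\alpha,1)$. For $u,v\in B(x,1)$, the linear functionals $(G_th)(u)$ and $|u-v|^{-\alpha'}((G_th)(u)-(G_th)(v))$ on $L^2(B(y,1))$ have norm $O(e^{-4\kappa_0|x-y|})$. Applied to $\xi$, they have all moments of this order. Kolmogorov's continuity criterion gives the second bound.

(c) Let $j\ge1$. The kernel of $C_t=(A+1/t)^{-1}$ on the torus dominates the one on $\eps\Z^2$. The Fourier symbol of $A+1/t$ is at most $|p|^2+2/t$. Hence $C_t(0,0)\ge\frac1{2\pi}\log(\ell/\eps)-O(1)$, which gives the claim. The case $j=0$ is trivial.

(d) Let $\rho=(\log R)^2$ and $\lambda=\log(R/\rho)$. Let $\vartheta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put
\[
\eta(u)=\vartheta\big(\lambda^{-1}\log(|u-y|/\rho\ell)\big).
\]
Then $1-\eta$ vanishes on $B(y,\rho\ell)$, and its derivatives are bounded at scale $\ell$. This gives the first bound. Lattice and continuum gradients of $\eta$ differ by $O(\eps\lambda^{-1}|u-y|^{-2})$. So integration in polar coordinates gives
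\[
|\nabla_\eps\eta|_2^2=\frac{2\pi\int(\vartheta')^2+o(1)}\lambda,\qquad\frac{|\eta|_2^2}{t'}+t\,|\Delta^\eps\eta|_2^2=O(\lambda^{-2}).
\]
By \eqref{e:Ginv} and $m^2t'\le1$, we get $(\eta,\Gamma_j^{-1}\eta)=(2\pi\int(\vartheta')^2+o(1))/\log R$. Finally, $\int(\vartheta')^2$ can be taken arbitrarily close to $1$. \qed

\end{document}
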